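\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title[Sign-imbalance and real Wronskians]{Sign-imbalance and the least number of real solutions of the Wronski problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\S{{\mathcal S}}
\def\E{{\mathcal E}}
\def\D{{\mathcal D}}
\def\ps{{\mathsf p}}
\def\Wr{{\rm Wr}}
\newcommand{\ip}[1]{\langle #1 \rangle}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\begin{abstract}
Eremenko and Gabrielov showed that the sign-imbalance of the $p\times m$ rectangle is a lower bound for the number of real solutions of the Wronski problem. We find the order of growth of the true minimum. Fix $p\geq 3$ and leave aside the known case where $m$ and $p$ are both even. For all large $m$ outside a density zero set of odd integers, the minimum is $p^{mp/2}m^{-\gamma_p}$ up to powers of $\log m$, with an explicit exponent $\gamma_p$. Thus the sign-imbalance is too small by a power of $m$ when it is non-zero. When $p$ is odd, the real Wronski map is surjective for almost all odd $m$, although its degree is zero. We also find the minimum, up to a subexponential factor, for an infinite family of nearly square rectangles.
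\end{abstract}
\maketitle

\section{Introduction}

For a partition $\lambda$, let $I_\lambda$ be the sum of the signs of the reading words of the standard tableaux of shape $\lambda$. This number, the \emph{sign-imbalance} of $\lambda$, was studied by White~\cite{Whi} and Stanley~\cite{Sta}. Lam~\cite{Lam} explained its identities by viewing it as a signed count of chains in Young's lattice.

Sign-imbalance also bounds the number of real solutions of polynomial systems~\cite{EG2,SS}. The basic example is the \emph{Wronski problem}: find the $p$-dimensional spaces of polynomials of degree less than $m+p$ whose Wronskian is, up to a scalar, a given polynomial $g$ of degree at most $mp$. For real $g\neq 0$, let $R(g)$ be the number of real solutions, counted with multiplicity, and put
$$
\rho(m,p)=\min_g R(g), \qquad I(m,p)=|I_{(m^p)}|.
$$
The maximum of $R(g)$ is the number of complex solutions, and it is attained whenever $g$ has only real roots~\cite{MTV1}. For the minimum, Eremenko and Gabrielov~\cite{EG2} proved
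\begin{equation}\label{eq:EG}
\rho(m,p)\geq I(m,p).
\end{equation}

In this paper we determine how large $\rho(m,p)$ really is. Fix $p\geq 3$. Let $s$ be the largest integer with $s\leq\sqrt p$ and $s\equiv p \pmod 2$. Define $\vartheta\in[0,1)$, $\tilde p$ and $\gamma_p$ by
\begin{equation}\label{eq:gamma}
\sqrt p=s^{1-\vartheta}(s+2)^{\vartheta},\quad
\tilde p=(1-\vartheta)s^2+\vartheta(s+2)^2,\quad
\gamma_p=\frac{p^2+\tilde p-2}{4}.
\end{equation}
For example, $\gamma_3=3$, $\gamma_4=9/2$ and $\gamma_5=6+\log_3 5$. Our main result, Theorem~\ref{thm:main}, states that
\begin{equation}\label{eq:main}
\rho(m,p)=p^{mp/2}\,m^{-\gamma_p}\,(\log m)^{O(1)}.
\end{equation}
This holds for all large even $m$ when $p$ is odd, and for almost all odd $m$ for every $p\geq 3$. In this range, if $m+p$ is odd, then
\begin{equation}\label{eq:ratio}
\rho(m,p)=I(m,p)\; m^{(p^2-\tilde p)/4}\,(\log m)^{O(1)},
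\end{equation}
and the exponent of $m$ is positive. If $m$ and $p$ are both odd, then $I(m,p)=0$, yet by (\ref{eq:main}) every real $g$ has exponentially many real solutions.

\smallskip
Equality in (\ref{eq:EG}) is known for $p=2$~\cite{EG1}, and for $m,p$ both even, where $\rho(m,p)=0$~\cite{EG3}. The remaining cases were explored by large computer experiments~\cite{HHS}. Hein, Sottile and Zelenko~\cite{HSZ} showed that (\ref{eq:EG}) is strict for $m=p=3$. Mukhin and Tarasov~\cite{MT} found a second lower bound, a symmetric group character depending on the number of real roots of $g$. Levinson and Purbhoo~\cite{LP} proved that bound topologically, and observed in examples that neither of the two bounds is always attained. To our knowledge, the order of growth of $\rho(m,p)$ was not known for any $p\geq 3$ outside the case of two even parameters.

\smallskip
In Section~\ref{sec:wr} we recall the Wronski map and the two lower bounds. In Section~\ref{sec:chains} we estimate the Mukhin--Tarasov bound for every number of real roots. In Section~\ref{sec:few} we construct polynomials with few real solutions. The ones that match the lower bound have about a constant times $\log m$ real roots, and the main step is a rigidity statement, Lemma~\ref{lem:window}. In Section~\ref{sec:sign} we prove (\ref{eq:main}) and (\ref{eq:ratio}). There we also treat the rectangles whose area is one less than a power of two, such as $m=2^a+1$, $p=2^a-1$.

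\smallskip
We do not find $\rho(m,p)$ exactly. We also do not know whether the exceptional odd values of $m$ can be removed, or what happens for general nearly square rectangles.

\section{The real Wronski map}
\label{sec:wr}

\subsection{Young's lattice}
Throughout, $n=mp$ and $N=m+p$. Let $Y$ be Young's lattice, and let $\bar D\mu=\sum_{\nu\lessdot\mu}\nu$ be its down operator. We write $f^{\nu/\mu}$ for the number of standard tableaux of shape $\nu/\mu$, which is $0$ unless $\mu\subseteq\nu$. If $\mu\subseteq(m^p)$, its complement $\mu^\vee$ has parts $\mu^\vee_k=m-\mu_{p+1-k}$.

The letter $j$ denotes an integer with $0\leq j\leq n$ and $j\equiv n\pmod 2$, and $c=(n-j)/2$. We put
$$
\chi_j=\chi^{(m^p)}(2^c1^j)=\ip{s_{(m^p)},\ps_2^{\,c}\,\ps_1^{\,j}},
$$
where $\ps_k$ is a power sum. By the Murnaghan--Nakayama rule, $\chi_j$ is a signed count of chains in $Y$ which add $j$ boxes and then $c$ dominoes.

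\subsection{Wronskians on the circle}
Let $w=e^{i\theta}$, and let $E_k$ be the complex span of $w^{-k/2},w^{-k/2+1},\ldots,w^{k/2}$. Note that $E_{k-2}\subset E_k$. An element of $E_k$ is \emph{real} if it takes real values for real $\theta$. The substitution
$$
f(z)\longmapsto \cos(\theta/2)^k f(\tan(\theta/2))
$$
identifies the polynomials of degree at most $k$ with $E_k$, and it respects reality. Under it, the Wronski map sends a $p$-dimensional subspace $V\subset E_{N-1}$ to its Wronskian with respect to $\theta$, a point $\Wr(V)\in\P E_n$. We work in this model.

Let $A(V)$ be the set of lowest exponents of the non-zero elements of $V$, and $B(V)$ the set of highest exponents. Each set has $p$ elements. For $\mu\subseteq(m^p)$ put
$$
A_\mu=\{\mu_k+p-k-(N-1)/2 \;:\; 1\leq k\leq p\},
$$
so that $A_{\mu^\vee}=-A_\mu$. We say that $V$ has \emph{type} $(\mu,\nu)$ if $A(V)=A_\mu$ and $B(V)=-A_\nu$. The lowest and highest exponents of $\Wr(V)$ are then $|\mu|-n/2$ and $n/2-|\nu|$. Complex conjugation exchanges $\mu$ and $\nu$.

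Let $X_{\mu,\nu}$ be the Richardson variety of spaces whose type $(\mu',\nu')$ satisfies $\mu'\supseteq\mu$ and $\nu'\supseteq\nu$. It is empty unless $\mu\subseteq\nu^\vee$. In that case it is irreducible, of dimension $n-|\mu|-|\nu|$ and of degree $f^{\nu^\vee/\mu}$. The Wronski map is a linear projection without base points on the Grassmannian (see~\cite{EH,EG2}). So for $|\mu|=|\nu|=k$ and $\mu\subseteq\nu^\vee$,
\begin{equation}\label{eq:finite}
\Wr: X_{\mu,\nu}\to\P E_{n-2k}\quad\text{is finite of degree } f^{\nu^\vee/\mu}.
\end{equation}

\subsection{The two lower bounds}
The first bound is (\ref{eq:EG}). Its value was found by White.

\begin{thm}[\cite{Whi}]\label{thm:white}
Suppose $m\geq p\geq2$. If $m+p$ is even, then $I(m,p)=0$. Otherwise $I(m,p)$ is the number of shifted standard tableaux with parts $b_k=(m+p+1)/2-k$, $1\leq k\leq p$. That is,
$$
I(m,p)=\frac{(n/2)!}{b_1!\cdots b_p!}\prod_{k<l}\frac{b_k-b_l}{b_k+b_l}.
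$$
\end{thm}

\begin{thm}[{\cite{MT}; see also \cite[Corollary 1.4]{LP}}]\label{thm:MT}
If $g$ is a limit of real polynomials with $j$ distinct real roots and $c$ pairs of non-real roots, then $R(g)\geq|\chi_j|$. Hence $\rho(m,p)\geq\min_j|\chi_j|$.
\end{thm}

\section{Signed chains of boxes and dominoes}
\label{sec:chains}

In Sections~\ref{sec:chains}, \ref{sec:count} and~\ref{sec:rows}, the integer $p\geq3$ is fixed and $m$ is large. The positive constants $C,\eta$ and all implied constants depend only on $p$. They may change from line to line.

\subsection{The competing terms}
Let $\S=\{S: 1\leq S\leq p,\ S\equiv p \bmod 2\}$. Both $s$ and $s+2$ belong to $\S$. Define
$$
\Lambda=p^{n/2}m^{-(p^2-2)/4},\qquad t_S(j)=S^j\,p^{-j/2}\,m^{-S^2/4}.
$$
Then $\Lambda\, m^{-\tilde p/4}=p^{n/2}m^{-\gamma_p}$.

\begin{lem}\label{lem:opt}
For every real $j$ we have $\max_{S\in\S}t_S(j)\geq m^{-\tilde p/4}$. Equality holds at
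$$
j^*=\frac{(s+1)\log m}{\log(1+2/s)}.
$$
\end{lem}
\begin{proof}
By (\ref{eq:gamma}), $t_s(j)^{1-\vartheta}t_{s+2}(j)^{\vartheta}=m^{-\tilde p/4}$ for all $j$. This gives the inequality. At $j=j^*$ the terms $t_s$ and $t_{s+2}$ are equal. They are the largest terms, because $\log t_S(j^*)$ is concave in $S$.
\end{proof}

\subsection{Asymptotics}
In $p$ variables we have $s_{(m^p)}=(x_1\cdots x_p)^m$. Weyl's integration formula therefore gives
\begin{equation}\label{eq:weyl}
\chi_j=\frac1{p!}\int \Big(\sum x_k^2\Big)^c\Big(\sum x_k\Big)^j\prod_k x_k^{-m}\prod_{k<l}|x_k-x_l|^2\,dx .
\end{equation}
The integrand is unchanged when all the $x_k$ are multiplied by the same unit scalar. So we integrate over the torus $U(1)^p/U(1)$ with its Haar probability measure.

The factor $|\sum x_k^2|$ takes its maximum value $p$ exactly at the sign vectors $\epsilon\in\{\pm1\}^p$, where $\epsilon$ is identified with $-\epsilon$. We choose the representative with $S=\sum\epsilon_k\geq0$. Near it we use coordinates $x_k=\epsilon_ke^{i\phi_k}$ with $\sum\phi_k=0$. In these coordinates,
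\begin{align}
\Big(\sum x_k^2\Big)^c&=p^c\exp\big(-2c|\phi|^2/p+O(n|\phi|^3)\big),\label{eq:loc1}\\
\prod x_k^{-m}&=(-1)^{m(p-S)/2},\label{eq:loc2}\\
\prod_{k<l}|x_k-x_l|^2&=Q_\epsilon(\phi)\,\big(1+O(|\phi|^2)\big).\label{eq:loc3}
\end{align}
Here $Q_\epsilon$ is a positive multiple of the product of $(\phi_k-\phi_l)^2$ over the pairs with $\epsilon_k=\epsilon_l$. It is homogeneous of degree $(p^2+S^2)/2-p$. Since $\phi$ ranges over a space of dimension $p-1$,
\begin{equation}\label{eq:gauss}
\int e^{-a|\phi|^2}Q_\epsilon(\phi)\,d\phi=C_\epsilon\, a^{-(p^2+S^2-2)/4}\qquad(a>0),
\end{equation}
with $C_\epsilon>0$.

\begin{prop}\label{prop:many}
There is a constant $K=K(p)$ such that $\chi_j\geq p^{n/2}$ whenever $j\geq K\log m$.
\end{prop}
\begin{proof}
Near the identity, the first two factors of (\ref{eq:weyl}) have product
$$
p^{c+j}\exp\big(-(4c+j)|\phi|^2/2p+O(n|\phi|^3)\big),
$$
and $n\leq 4c+j\leq2n$. Fix a neighbourhood of the identity on which this has modulus at most $p^{c+j}e^{-n|\phi|^2/4p}$. Rescale $\phi$ by $\sqrt{4c+j}$ and apply dominated convergence. By (\ref{eq:gauss}), the neighbourhood contributes
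$$
(C+o(1))\,p^{c+j}(4c+j)^{-(p^2-1)/2},
$$
uniformly in $j$.

Outside the neighbourhood we have $|\sum x_k|\leq pe^{-\eta}$, so the contribution there is $O(p^{c+j}m^{-\eta K})$. Choose $K>p^2$ with $\eta K>p^2$. This error is then negligible, and $p^{c+j}=p^{n/2}p^{j/2}\geq p^{n/2}m^{p^2/2}$. The result follows.
\end{proof}

\begin{prop}\label{prop:few}
There are constants $C_S>0$, $S\in\S$, with the following property. Suppose $j\leq K\log m$, and suppose $j\geq4$ if $p$ is even. Then
$$
\chi_j=\Lambda\sum_{S\in\S}(-1)^{m(p-S)/2}\,C_S\,t_S(j)\,\big(1+O(m^{-1/3})\big).
$$
If $p$ is even, then $|\chi_0|\asymp\Lambda$.
\end{prop}
\begin{proof}
Put $\delta=m^{-1/2}\log m$. Outside the balls $|\phi|\leq\delta$ about the sign vectors, $|\sum x_k^2|\leq pe^{-\eta\delta^2}$. Also $|\sum x_k|^j\leq p^j=m^{O(1)}$. So this region contributes $O(p^ce^{-\eta\log^2m})$, which is absorbed by the error terms.

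Inside a ball, $2c/p=m-j/p$. So (\ref{eq:loc1}) equals $p^ce^{-m|\phi|^2}(1+O(m^{-1/3}))$. If $S\geq1$, then
$$
\Big(\sum x_k\Big)^j=(S+O(\delta))^j=S^j\big(1+O(m^{-1/3})\big).
$$
By (\ref{eq:loc2})--(\ref{eq:gauss}), the ball contributes a positive constant times
$$
(-1)^{m(p-S)/2}\,p^c\,S^j\,m^{-(p^2+S^2-2)/4}\,\big(1+O(m^{-1/3})\big).
$$
Now $p^cS^jm^{-(p^2+S^2-2)/4}=\Lambda t_S(j)$, and every $S\in\S$ occurs.

Balls with $S=0$ occur only when $p$ is even. Such a ball contributes $O(\Lambda p^{-j/2}(C\delta)^j)$. For $j\geq4$ this is $O(m^{-1/3}\Lambda t_2(j))$. For $j=0$ these balls give contributions of order $\Lambda$, all of the same sign, and they dominate the others.
\end{proof}

Only the case of even $p$ and $j=2$ remains.

\begin{lem}\label{lem:two}
If $p$ is even and $m$ is odd, then $|\chi_2|=|\chi_0|/m$.
\end{lem}
\begin{proof}
The $2$-quotient of $(m^p)$ consists of two rectangles with $p/2$ rows, of widths $(m+1)/2$ and $(m-1)/2$. The standard domino tableaux of shape $(m^p)$ correspond to shuffles of standard tableaux of these two rectangles, and they all have the same Murnaghan--Nakayama sign (see~\cite[Section 2.7]{JK}). So there are $|\chi_0|$ of them.

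The first domino is horizontal or vertical according to which rectangle receives the first entry. The two kinds of tableaux therefore number $|\chi_0|(m\pm1)/2m$. Since $\ps_2=s_{(2)}-s_{(1,1)}$ and $\ps_1^2=s_{(2)}+s_{(1,1)}$, the difference of these two numbers is $|\chi_2|$.
\end{proof}

\subsection{A uniform lower bound}

\begin{thm}\label{thm:lower}
There is a set $\E$ of odd integers with $|\E\cap[1,M]|=O(M/\log M)$ and the following property. If $m\notin\E$ is large, and $m,p$ are not both even, then for all $j$,
$$
|\chi_j|\geq\eta\, p^{n/2}\,m^{-\gamma_p}\,(\log m)^{-2}.
$$
\end{thm}
\begin{proof}
Proposition~\ref{prop:many} covers $j\geq K\log m$. If $p$ is even, then $\tilde p\geq s^2\geq4$, so Proposition~\ref{prop:few} and Lemma~\ref{lem:two} cover $j=0$ and $j=2$.

In all other cases the expansion of Proposition~\ref{prop:few} applies. Put $\tau_S=C_St_S(j)$ and $\tau=\max_S\tau_S$. By Lemma~\ref{lem:opt}, it is enough to show that $|\chi_j|\geq\Lambda\tau/(3\log^2m)$. For even $m$ this is clear, since all the terms are positive.

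Let $m$ be odd. When $S$ and $S+2$ lie in $\S$, put
$$
L_S=\log\frac{\tau_{S+2}}{\tau_S}=j\log\Big(1+\frac2S\Big)-(S+1)\log m+\log\frac{C_{S+2}}{C_S}.
$$
Let $\E$ consist of the odd $m\geq3$ for which $|L_S|<(\log m)^{-2}$ for some $S$ and some $j\leq K\log m$. For $m\in[M/2,M]$ there are $O(\log M)$ pairs $(S,j)$. Each pair confines $\log m$ to an interval of length $O((\log M)^{-2})$. Summing over dyadic ranges gives the stated bound for $\E$.

Now let $m\notin\E$. We have $L_{S+2}\leq L_S-2\log m+O(1)$. So the $L_S$ decrease, and at most one of them has absolute value below $\frac12\log m$. It follows that, apart from $\tau$ itself and at most one neighbouring term, every $\tau_S$ is at most $\tau m^{-1/2}$. The neighbouring term is at most $\tau\exp(-(\log m)^{-2})$. Hence
$$
|\chi_j|\geq\Lambda\tau\Big(1-e^{-1/\log^2m}-O(m^{-1/3})\Big)\geq\frac{\Lambda\tau}{3\log^2m}.\qedhere
$$
\end{proof}

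\section{Wronskians with few real solutions}
\label{sec:few}

We place $c$ roots very close to $w=0$, their conjugates very close to $w=\infty$, and the other $j$ roots far apart on the unit circle. The idea of concentrating the roots at a conjugate pair of points comes from~\cite{EG3}, where $j=2$. Releasing the roots one at a time is the method of~\cite{EG2}. In Sections~\ref{sec:down} and~\ref{sec:window}, $m$ and $p$ are arbitrary.

\subsection{Conjugate pairs and the down operator}\label{sec:down}

\begin{definition}
An element $h\in E_{n-2k}$ is \emph{$k$-regular} if both of its extreme coefficients are non-zero and, for all $\mu,\nu\subseteq(m^p)$ of size $k$, it has exactly $f^{\nu^\vee/\mu}$ distinct preimages in $X_{\mu,\nu}$. If $h$ is also real, let $r_h(\mu)$ be the number of its real preimages in $X_{\mu,\mu}$, and put $r_h=\sum_{|\mu|=k} r_h(\mu)\,\mu\in\Z Y$.
\end{definition}

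By (\ref{eq:finite}), the $k$-regular elements contain a non-empty Zariski open subset of $E_{n-2k}$.

\begin{lem}\label{lem:down}
Let $h$ be real and $k$-regular, with $k\geq1$. For small $\varepsilon>0$, the element $\tilde h=(1-\varepsilon w)(1-\varepsilon w^{-1})h$ is real and $(k-1)$-regular, and $r_{\tilde h}=\bar D\,r_h$.
\end{lem}
\begin{proof}
Let $|\mu|=|\nu|=k-1$ with $\mu\subseteq\nu^\vee$, and regard $h$ as an element of $E_{n-2k+2}$. Every preimage of $h$ in $X_{\mu,\nu}$ has a type $(\mu',\nu')$ with $\mu'\gtrdot\mu$ and $\nu'\gtrdot\nu$. So the number of distinct preimages is
$$
\sum_{\mu'\gtrdot\mu,\ \nu'\gtrdot\nu}f^{(\nu')^\vee/\mu'}=f^{\nu^\vee/\mu}.
$$
This is the degree of the map (\ref{eq:finite}).

A finite surjective map from an irreducible variety to a smooth one is open, and no fibre has more points than the degree. Therefore $\tilde h$, which is close to $h$, has exactly one preimage near each preimage of $h$, and no others.

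When $\mu=\nu$, this bijection commutes with complex conjugation, so it matches real points with real points. A real preimage of $h$ has $\mu'=\nu'$. Thus $r_{\tilde h}(\mu)=\sum_{\mu'\gtrdot\mu}r_h(\mu')$.
\end{proof}

Applying the lemma $c$ times to a real $c$-regular $h\in E_j$ gives a real $g\in E_n$, all of whose preimages are simple, with
\begin{equation}\label{eq:count}
R(g)=\sum_{|\mu|=c}f^\mu\, r_h(\mu).
\end{equation}

\subsection{Separated real roots}\label{sec:window}
The next lemma shows that $r_h(\mu)$ vanishes for most $\mu$. The linear system in its proof is of Calogero--Moser type. Matrices of this kind were applied to reality questions for Wronskians in~\cite{MTV2}.

\begin{lem}\label{lem:window}
Let $j\geq1$, and let $\theta_1,\ldots,\theta_j$ be real numbers at mutual distance at least $\pi/j$ modulo $2\pi$. Let $V\subset E_{N-1}$ be a real $p$-dimensional space with Wronskian
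\begin{equation}\label{eq:h}
h=\prod_{a=1}^j\sin\frac{\theta-\theta_a}{2}.
\end{equation}
Then every $\xi\in B(V)\setminus A(V)$ satisfies $|\xi|\leq j^2$.
\end{lem}
\begin{proof}
Let $f_1,\ldots,f_p$ be a real basis of $V$, and define
$$
\D f=\frac{\Wr(f_1,\ldots,f_p,f)}{\Wr(f_1,\ldots,f_p)}=f^{(p)}+c_1f^{(p-1)}+\cdots+c_pf .
$$
The coefficients $c_k$ are real for real $\theta$. They have at most simple poles, located at the $\theta_a$, and $c_1=-h'/h$.

We first describe the image of $\D$ near $\theta_a$. Put $t=\theta-\theta_a$. As $\theta_a$ is a simple zero of $h$, the elements of $V$ vanish there to orders $0,1,\ldots,p-2,p$. So any $f$ holomorphic near $\theta_a$ can be written as
$$
f=v+\beta t^{p-1}+O(t^{p+1}),
$$
with $v\in V$ and a scalar $\beta$. The operator $\D$ kills $v$ and sends the remainder to $O(t)$. Moreover $\D t^{p-1}$ has real Laurent coefficients and a simple pole with residue $-(p-1)!$. Hence there is a \emph{real} number $u_a$, independent of $f$, such that
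\begin{equation}\label{eq:local}
\D f=\beta'\,(t^{-1}+u_a)+O(t)\quad\text{for some scalar }\beta'.
\end{equation}

Now let $\psi=w^{-\xi}\,\D w^{\xi}$. This is a rational function of $w$, with at most simple poles at the points $e^{i\theta_a}$ and no other poles. Comparing extreme terms of the Wronskians gives
$$
\psi|_{w=0}=\prod_{\alpha\in A(V)}i(\xi-\alpha)\neq0,\qquad
\psi|_{w=\infty}=\prod_{\alpha\in B(V)}i(\xi-\alpha)=0.
$$
So there is a non-zero complex vector $y=(y_1,\ldots,y_j)$ with
$$
\psi=\sum_b \frac{iy_b}{e^{i(\theta-\theta_b)}-1}=\sum_b y_b\Big(\frac12\cot\frac{\theta-\theta_b}2-\frac i2\Big).
$$
Let $G$ be the real matrix with $G_{aa}=0$ and $G_{ab}=\frac12\cot\frac{\theta_a-\theta_b}2$ for $a\neq b$. Apply (\ref{eq:local}) to $f=w^\xi$, for which $\D f$ is a non-zero constant times $e^{i\xi t}\psi$. This gives
$$
i\xi y_a+(Gy)_a-\frac i2\sum_by_b=u_ay_a\qquad(1\leq a\leq j).
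$$
Multiply by $\bar y_a$, sum over $a$, and take imaginary parts. The numbers $u_a$ drop out, and
$$
\xi\,|y|^2=\tfrac12\Big|\sum_b y_b\Big|^2-{\rm Im}\,(y^*Gy).
$$
The entries of $G$ have absolute value at most $j/\pi$, so $\|G\|\leq j^2/\pi$. Therefore $|\xi|\leq j/2+j^2/\pi\leq j^2$.
\end{proof}

\begin{definition}
A partition $\mu\subseteq(m^p)$ of size $c$ is \emph{$j$-central} if the set $A_\mu\setminus[-j^2,j^2]$ is symmetric about $0$. We then put $S(\mu)=|A_\mu\cap[-j^2,j^2]|$.
\end{definition}

Clearly $S(\mu)\equiv p\pmod 2$. The elements of $A_\mu$ sum to $-j/2$, so $S(\mu)\geq1$ when $j\geq1$.

\begin{thm}\label{thm:central}
For all $m,p$ and all $j\geq1$,
$$
\rho(m,p)\leq\sum_{\mu\ j\text{-central}}f^\mu\,S(\mu)^j.
$$
\end{thm}
\begin{proof}
The real multiples of the functions (\ref{eq:h}) allowed in Lemma~\ref{lem:window} contain a non-empty open set of real elements of $E_j$. So we may choose such an $h$ which is $c$-regular.

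A real preimage $V$ of $h$ in $X_{\mu,\mu}$ has $A(V)=A_\mu$ and $B(V)=-A_\mu$. By Lemma~\ref{lem:window}, $\mu$ is then $j$-central. So $r_h(\mu)=0$ for all other $\mu$.

If $\mu$ is $j$-central, then $A_\mu$ and $A_{\mu^\vee}=-A_\mu$ agree outside $[-j^2,j^2]$. Thus $\mu^\vee$ and $\mu$ differ only in the middle $S(\mu)$ rows. It follows that $r_h(\mu)\leq f^{\mu^\vee/\mu}\leq S(\mu)^j$. Now use (\ref{eq:count}).
\end{proof}

\subsection{Counting central partitions}\label{sec:count}

\begin{thm}\label{thm:upper}
For fixed $p\geq3$ and all large $m$,
$$
\rho(m,p)\leq p^{n/2}\,m^{-\gamma_p}\,(\log m)^C.
$$
\end{thm}
\begin{proof}
Choose $j\equiv n\pmod2$ with $|j-j^*|\leq1$. Then $j\asymp\log m$. By Lemma~\ref{lem:opt}, $t_S(j)=O(m^{-\tilde p/4})$ for all $S\in\S$.

Let $|\mu|=c$. Write $A_\mu=\{\alpha_1>\cdots>\alpha_p\}$ and $\ell_k=\mu_k+p-k$, and put $L=\sum\ell_k=c+\binom p2$. Frobenius' formula is
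$$
f^\mu=\frac{c!}{L!}\binom{L}{\ell_1,\ldots,\ell_p}\prod_{k<l}(\alpha_k-\alpha_l).
$$
We have $c!/L!\asymp m^{-p(p-1)/2}$. By Stirling's formula, the multinomial coefficient is at most
$$
C\,p^L\,L^{-(p-1)/2}\exp\Big(-\eta\sum_k(\ell_k-L/p)^2/L\Big).
$$
Also $\sum_k(\ell_k-L/p)^2=|\alpha|^2-j^2/4p$. Hence
\begin{equation}\label{eq:fmu}
f^\mu\leq C\,p^c\,m^{-(p^2-1)/2}\,e^{-2\eta|\alpha|^2/m}\prod_{k<l}(\alpha_k-\alpha_l).
\end{equation}

We sum this over the $j$-central $\mu$ with $S(\mu)=S$. There are $j^{O(1)}$ choices for the middle $S$ exponents, and their mutual differences have product $j^{O(1)}$. The other $\binom p2-\binom S2$ differences are each at most $2|\alpha|$. So their product, multiplied by $e^{-\eta|\alpha|^2/m}$, is $O(m^{(\binom p2-\binom S2)/2})$.

By symmetry, the outer exponents are determined by the $(p-S)/2$ positive ones. Summing the remaining factor $e^{-\eta|\alpha|^2/m}$ over these gives $O(m^{(p-S)/4})$. Finally,
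$$
\frac12\Big(\binom p2-\binom S2\Big)+\frac{p-S}4=\frac{p^2-S^2}4.
$$
Therefore
$$
S^j\sum_{S(\mu)=S}f^\mu\leq j^{C}\,p^c\,S^j\,m^{-(p^2+S^2-2)/4}=j^C\,\Lambda\, t_S(j).
$$
Sum over $S\in\S$ and apply Theorem~\ref{thm:central}.
\end{proof}

\section{Sign-imbalance and the true minimum}
\label{sec:sign}

\subsection{A fixed number of rows}\label{sec:rows}
The estimates of the last two sections match.

\begin{thm}\label{thm:main}
Fix $p\geq3$, and define $\gamma_p$ by (\ref{eq:gamma}). There are a constant $C$ and a set $\E$ of odd integers, with $|\E\cap[1,M]|=O(M/\log M)$, such that
$$
(\log m)^{-C}\leq\frac{\rho(m,p)}{p^{mp/2}\,m^{-\gamma_p}}\leq(\log m)^C
$$
for all large $m\notin\E$ for which $m$ and $p$ are not both even. The upper bound holds for all large $m$.
\end{thm}
\begin{proof}
The lower bound follows from Theorems~\ref{thm:MT} and~\ref{thm:lower}. The upper bound is Theorem~\ref{thm:upper}.
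\end{proof}

\begin{cor}\label{cor:sharp}
Fix $p\geq3$, and let $m\notin\E$ be large.
\begin{enumerate}
\item If $m+p$ is odd, then (\ref{eq:ratio}) holds. In particular the sign-imbalance bound (\ref{eq:EG}) is not attained.
\item If $m$ and $p$ are odd, then the real Wronski map is surjective.
\end{enumerate}
\end{cor}
\begin{proof}
For odd $m+p$, Theorem~\ref{thm:white} and Stirling's formula give $I(m,p)\asymp p^{n/2}m^{-(p^2-1)/2}$. We have $(p^2-1)/2-\gamma_p=(p^2-\tilde p)/4$. This is positive because $\tilde p<(s+2)^2\leq p^2$. The second statement says that $\rho(m,p)>0$.
\end{proof}

\begin{remark}
The proof shows that $\min_j|\chi_j|$ equals $\rho(m,p)$ up to powers of $\log m$, for the values of $m$ in Theorem~\ref{thm:main}. The minimum does not come from polynomials without real roots. For example, let $p=3$ and let $m$ be even. Every such polynomial has at least $|\chi_0|\asymp3^{n/2}m^{-2}$ real solutions. The true minimum is about $3^{n/2}m^{-3}$, and the sign-imbalance has order $3^{n/2}m^{-4}$.
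\end{remark}

\subsection{Nearly square rectangles}
When $p$ grows with $m$, the expansion of Proposition~\ref{prop:few} no longer applies. For special values of $n$, arithmetic can take its place.

Let $m$ and $p$ be odd, and put $\lambda=(m^p)$ and $n=2q+1$. The $2$-core of $\lambda$ is $(1)$. Its $2$-quotient consists of two rectangles $\lambda^0,\lambda^1$, with $p$ rows in total. Write $H(\cdot)$ for the product of the hook lengths. Let $\lambda^-$ be $\lambda$ with its corner removed. The number of standard domino tableaux of shape $\lambda^-$ is
$$
T=|\chi_1|=\frac{q!}{H(\lambda^0)H(\lambda^1)}\geq\frac{q!}{N^q}.
$$
When $m/p$ is bounded above and below, this gives $\log T\geq\frac14n\log n-O(n)$.

\begin{thm}\label{thm:square}
Suppose $n=mp$ is one less than a power of $2$. Then the real Wronski map is surjective. If moreover $1<p\leq m\leq\kappa p$, then
$$
T\exp(-Cn^{5/6}\log n)\leq\rho(m,p)\leq T,
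$$
where $C$ depends only on $\kappa$.
\end{thm}
\begin{proof}
\emph{The upper bound.} By (\ref{eq:count}) with $j=1$, we have $\rho(m,p)\leq\sum_{|\mu|=q} f^\mu f^{\mu^\vee/\mu}$. Consider
$$
\ip{s_\lambda,\ps_2[s_\mu]\,\ps_1}=\ip{s_{\lambda^-},\ps_2[s_\mu]}.
$$
The left side is the trace of an involution on a multiplicity space of dimension $\ip{s_\lambda,s_\mu^2\,\ps_1}=f^{\mu^\vee/\mu}\leq1$. So its absolute value is $f^{\mu^\vee/\mu}$. By Littlewood's formula~\cite[I.5, Example 24]{Mac}, the right side is a Littlewood--Richardson coefficient times a sign which does not depend on $\mu$. Since $\ps_2^{\,q}=\sum f^\mu\,\ps_2[s_\mu]$, we get $\sum f^\mu f^{\mu^\vee/\mu}=|\chi_1|=T$.

\emph{Non-vanishing.} Let $j=2k+1$, so that $c=q-k$. The central character
$$
\omega=\binom n{2c}(2c-1)!!\;\frac{\chi_j}{f^\lambda}=\frac{\chi_j\,H(\lambda)}{2^c\,c!\,j!}
$$
is an integer. The partitions $\lambda$ and $(n)$ have the same $2$-core, so they lie in the same $2$-block~\cite[Section 6.1]{JK}. Hence $\omega\equiv\binom n{2c}(2c-1)!!\pmod2$. This is odd, because $n+1$ is a power of $2$. So $\chi_j\neq0$ for every $j$, and surjectivity follows from Theorem~\ref{thm:MT}.

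\emph{The lower bound.} We may assume $k\geq1$. Put
$$
y=q(q-1)\cdots(q-k+1)\,\chi_j/T.
$$
We claim that $y$ is an integer. We have $\chi_j=\sum_{|\nu|=j}f^\nu\chi^{\lambda/\nu}(2^c)$, and only partitions $\nu$ with $2$-core $(1)$ contribute. Counting domino tableaux by $2$-quotients, the contribution of $\nu$ to $y$ is
$$
\pm f^\nu\prod_{e=0,1}\frac{|\lambda^e|!}{|\lambda^e/\nu^e|!}\,\frac{f^{\lambda^e/\nu^e}}{f^{\lambda^e}}
=\pm f^\nu\,s^*_{\nu^0}(\lambda^0)\,s^*_{\nu^1}(\lambda^1).
$$
Here the $s^*$ are shifted Schur functions, and they take integer values on partitions~\cite[Theorems 8.1 and 11.1]{OO}. This proves the claim.

Now we bound the valuation $v_\ell(y)$ for primes $\ell$. If $\ell\geq N$, then $\ell$ divides no hook length of $\lambda$, $\lambda^0$ or $\lambda^1$. So $v_\ell(T)=v_\ell(q!)$, and the integrality of $\omega$ gives $v_\ell(\chi_j)\geq v_\ell(c!\,j!)$. Thus
$$
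v_\ell(y)\geq v_\ell(j!)\geq\lfloor2k/\ell\rfloor\qquad(\ell\geq N).
$$
The hook lengths in a row of a rectangle are consecutive integers. So at least $q/d-p$ hook lengths of $\lambda^0$ and $\lambda^1$ are divisible by any given $d$. Taking $d$ to run over the powers of $\ell$, we get $v_\ell(T)\leq W$, where $W=N\log_2n$. Since $\chi_j$ is an integer,
$$
v_\ell(y)\geq\lfloor k/\ell\rfloor-W\qquad\text{for every prime }\ell.
$$

Use the first bound for $N\leq\ell\leq2k$ and the second for $\ell\leq k/W$. These ranges are disjoint, since $k<N^2$. Recall that $\sum_{\ell\leq x}(\log\ell)/\ell=\log x+O(1)$ and $\sum_{\ell\leq x}\log\ell=O(x)$. As $y$ is a non-zero integer,
$$
\log|y|\geq2k\log(k/N)+k\log(k/W)-O(k).
$$
This remains true if either range is empty. Since $|\chi_j|/T\geq|y|\,n^{-k}$, we obtain
$$
\log\frac{|\chi_j|}{T}\geq3k\log\frac k{k_0}\geq-\frac{3k_0}{e},
$$
where $k_0$ is an absolute constant times $(N^2Wn)^{1/3}$. When $p\leq m\leq\kappa p$ we have $N=O(\sqrt n)$, so $k_0=O(n^{5/6}\log n)$. Theorem~\ref{thm:MT} completes the proof.
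\end{proof}

For $m=2^a+1$ and $p=2^a-1$, the sign-imbalance is zero. Nevertheless, by Theorem~\ref{thm:square}, every real Wronskian has at least $n^{n/4}e^{-O(n)}$ real solutions.

\end{document}
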